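\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\newcommand{\zt}{{\mathbb Z}^2}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dof}{\bf}

\title{Slow Extinction of the Planar\\ Threshold-Two Contact Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\renewcommand{\thefootnote}{}
\footnotetext{{\bf Key words:} threshold contact process, bootstrap percolation with recovery, sharp phase transition, metastability}
\footnotetext{{\bf Mathematics Subject Classifications:} Primary 60K35; Secondary 82C22}

\begin{abstract}
We consider the contact process on $\zt$ in which a birth requires two occupied neighbors, started from product measure with density $p$. For every sufficiently small death rate we prove that the transition in $p$ is sharp. Above the critical density the process converges to its upper invariant measure. At and below it, the density at large times $t$ is at most $(\log t)^C/t$, so the critical process dies out. The exponent $1$ cannot be replaced by a larger constant. A recent phenomenological theory placed the limit of stability at exponent $1/2$.
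\end{abstract}

\section{Introduction}

The {\dof threshold-two contact process} $(\xi_t)_{t\ge0}$ is the following Markov process on subsets of $\zt$. Sites in $\xi_t$ are {\dof occupied}, and the others are {\dof vacant}. Initially, sites are occupied independently with probability $p$. Afterwards,
\begin{itemize}
\item[(T1)] a vacant site with at least two occupied nearest neighbors becomes occupied at rate $1$;
\item[(T2)] an occupied site becomes vacant at rate $\mu>0$.
\end{itemize}
Write $\rho_t=\P(0\in\xi_t)$. The process {\dof dies out} if $\rho_t\to0$, and the {\dof critical density} $p_c=p_c(\mu)$ is the supremum of those $p$ for which it does so. The process $\xi^1_t$ started from all of $\zt$ converges in law to the {\dof upper invariant measure} $\nu$. When $\mu$ is small, $\nu$ is nontrivial and $0<p_c<1$. We prove the following.

\begin{thm}[sharp transition]\label{main}
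There are constants $C,\mu_0>0$ such that for every $\mu<\mu_0$:
\begin{itemize}
\item[\rm(i)] if $p\le p_c$, then $\rho_t\le (\log t)^C/t$ for all $t\ge t_0:=\exp(\mu^{-1/100})$;
\item[\rm(ii)] if $p>p_c$, then $\xi_t$ converges in law to $\nu$.
\end{itemize}
\end{thm}

\begin{thm}[critical decay]\label{lower}
Let $\eps>0$. If $\mu$ is small enough and $p=p_c$, then $\rho_t\ge t^{-1-\eps}$ for all large $t$.
\end{thm}

\paragraph{Earlier results.}
When $\mu=0$ the model is bootstrap percolation, in which every $p>0$ fills the lattice \cite{AL,H}. For small $\mu>0$, nontriviality of $\nu$ goes back to Toom \cite{T} and to Durrett and Gray (see \cite{D}). Chen \cite{C1} studied the version in which the two parents must be diagonally adjacent, and proved that $\rho_t$ decays algebraically if $p$ is small enough in terms of $\mu$. In three or more dimensions, by contrast, $p_c=0$ for small $\mu$ \cite{C2}. Hartarsky and Toninelli \cite{HT} and Olesker-Taylor and Stauffer \cite{OS} proved that the planar process survives if $\mu$ is small enough in terms of $p$. These results concern the two sides of the phase diagram, and do not reach the critical curve.

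Fontes and Schonmann \cite{FS} asked whether a threshold contact process that survives from a product measure must converge in law, and answered this for $p\ge1/(1+\mu)$. Theorem \ref{main} answers it on $\zt$ for all $p$, when $\mu$ is small. They also proved a sharp transition on trees of large degree, for a range of rates. There, as in the mean-field model, the process survives at $p_c$. In the plane it does not.

\paragraph{Comparison with numerical results.}
Lorenzoni, \'Odor, Ferreira and Juh\'asz \cite{LOFJ} simulated a variant of the model, described below. They found a phase in which $\rho_t\approx t^{-\delta}$, with $\delta$ depending on the parameters, and asked when such decay can continue forever. By comparing the growth of one large droplet with the disappearance of small ones, they concluded that $\delta\le1/2$ is unstable, and treated the decay as asymptotic for $\delta>1/2$. Our theorems show that, for small $\mu$, the boundary lies at $1$ instead: decay with any exponent below $1$ is transient. The death rates simulated in \cite{LOFJ} are larger than those we can handle, but we expect the same conclusion there.

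Theorem \ref{lower} identifies the critical exponent only in the limit $\mu\to0$. We have not proved the following stronger statement.

\begin{conj}\label{conj}
For fixed small $\mu$ and $p=p_c$, we have $\rho_t=t^{-1+o(1)}$.
\end{conj}

\paragraph{Variant models.}
Let $1=r_2\le r_3\le r_4$, and replace (T1) by the rule that a vacant site with $j\ge2$ occupied neighbors becomes occupied at rate $r_j$. The {\dof quadratic contact process} has $r_j=\binom j2$, and the model of \cite{LOFJ} has $r_j=j/2$.

\begin{thm}[variant rates]\label{variant}
Theorems \ref{main} and \ref{lower} hold for these models, with constants depending on $r_4$.
\end{thm}

\paragraph{Outline of proof.}
A square droplet of side $k$ lives for a time of about $e^{\beta k}$. If such droplets occur with probability $e^{-\alpha k}$, then the decay exponent should be $\alpha/\beta$. A larger droplet, of side $K$, gains $k$ lines by absorbing one of them. This takes time of order $K$, so growth can continue until $K\approx e^{\beta k/2}$. It takes $2K/k$ absorptions, and each has probability about $Ke^{-\alpha k}$. Thus squares of side $K$ occur with probability $e^{-\alpha'K}$, where
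$$\alpha'=2\alpha-\beta .$$
The fixed point $\alpha=\beta$ is unstable. If $\alpha<\beta$, then iterating over a tower of scales drives $\alpha$ to $0$, and a droplet can grow forever.

Section \ref{sec:drop} shows how droplets persist and merge, using a version of Toom's contour argument \cite{T,G,SST} that counts deaths exactly. The use of small long-lived droplets to feed a large one appears in \cite{OS}. Here we need their lifetime up to polynomial factors in $k$.

Section \ref{sec:ub} turns the iteration into a finite-size criterion, and then shows that large clusters are rare when the criterion fails. For this we sum over thinned records of the growth of one rectangle, balancing their number against their probability, as Gravner and Holroyd \cite{GH} did for local bootstrap percolation. We combine this with disjoint occurrence of smaller clusters, as in \cite{AL,H}, and limit the number of records by the time that growth takes. The same estimate gives Theorem \ref{lower} in Section \ref{sec:lb}.

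\section{Droplets}\label{sec:drop}

We assume throughout that $\mu$ is sufficiently small, so that
$$k_0:=\mu^{-1/200}$$
is large. Note that $\log(6/\mu)\le300\log k$ for $k\ge k_0$. The letters $c,C,C_1,\dots$ denote positive absolute constants. Distances are $\ell^\infty$ unless stated otherwise. A $k$-square has $k$ sites on a side, and a {\dof line} of a rectangle is a row or a column.

Each site carries Poisson processes of {\dof birth marks} (rate 1) and {\dof death marks} (rate $\mu$). We write $\xi^\Lambda$ for the process in which all sites outside $\Lambda$ are kept vacant, and $\zeta^\Lambda$ for that process started with $\Lambda$ full. An event is {\dof increasing} if it is preserved by adding initial sites or birth marks and by deleting death marks. Increasing events are positively correlated, by the Harris--FKG inequality.

Suppose that a site is occupied in one process and vacant in a second that uses the same marks. At its last birth in the first process, one of its neighbors was a discrepancy of the same kind, unless the site is outside the domain of the second process. Repeating this gives a {\dof discrepancy path}, which ends at time $0$ or outside that domain.

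Fix a large constant $M$. The {\dof cell} $(x,n)$, of {\dof level} $n\ge0$, stands for $\{x\}\times[nM,(n+1)M]$. Sets of cells are connected in the nearest-neighbor sense of $\mathbb Z^3$. A cell is
\begin{itemize}
\item {\dof vacant} if its site is vacant at some time in it;
\item {\dof lethal} if it contains a death mark;
\item {\dof faulty} if it is lethal or contains no birth mark;
\item {\dof bad} if it or the cell $(x,n-1)$ below it is faulty.
\end{itemize}
A finite nonempty connected set of cells is {\dof dense} if at least $1/7$ of its cells are bad. A region is {\dof $\ell$-calm} if it meets no dense set with at least $\ell$ cells. Calmness is an increasing event.

\begin{lemma}[dense sets]\label{dense}
For a suitable $M$, and all $\ell\ge1$ and $k\ge0$, the probability that a given cell lies in a dense set with at least $\ell$ cells, at least $k$ of them lethal, is at most $e^{-20\ell}(C_1\mu)^k$.
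\end{lemma}

\begin{proof}
Fix $\eps$ with $324\eps^{1/14}\le e^{-21}$, and take $e^{-M}+M\mu\le\eps$. At most $36^m$ connected sets of size $m$ contain the given cell. If such a set is dense, then at least $m/14$ of the at most $2m$ cells in it or directly below it are faulty. Specifying $k$ lethal cells and the other faulty ones bounds the probability by $\sum_{m\ge\ell}36^m3^{2m}(M\mu)^k\eps^{m/14-k}$.
\end{proof}

A {\dof corner} is a pair $\{u,v\}$ of perpendicular unit vectors. A set $V$ of cells is {\dof closed} for this corner if every non-lethal $(x,n)\in V$ satisfies
\begin{equation}\label{closed}
\begin{gathered}
(x,n-1)\in V,\quad\text{and, unless $(x,n)$ is bad,}\\
(x+u,n-1)\in V\ \text{ or }\ (x+v,n-1)\in V.
\end{gathered}
\end{equation}
Unions and connected components of closed sets are closed. By (T1) and (T2), the set of all vacant cells satisfies (\ref{closed}), for every corner, at each of its non-lethal cells with $n\ge1$ and $x$ in the domain.

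\begin{lemma}[contours]\label{toom}
Let $V$ be finite, connected and closed, and let $z,z'\in V$ have sites at $\ell^1$-distance $d(z,z')$. There is a connected $W\subseteq V$ containing $z$ and $z'$, with at least $1+d(z,z')$ lethal cells and at least $|W|/6$ bad cells.
\end{lemma}

\begin{proof}
We use only that lethal cells are bad. Regard $V$ as a graph, and allow some edges within its top level to be deleted, provided that it stays connected. Put $\psi(x,n)=\langle x,u+v\rangle$. Mark $z,z'$ and two cells $y,y'$ of the top level. We show, by induction on the number of vertices and edges, that some connected $W\subseteq V$ contains the four marked cells, has at least $1+d(z,z')$ lethal cells, and has a number $s$ of bad cells satisfying
$$|W|\le 6s-5-5\big(\psi(y)-\psi(y')\big).$$
Taking $y=y'$ then gives the lemma. If $V$ is a single cell, that cell is lethal and the claim holds.

Suppose that the top level contains an edge, and delete it. If the marked cells lie in one component, apply induction to that component. Otherwise there are two components, and in each we replace the missing marked cells by its endpoint of the deleted edge. The union of the two resulting sets is connected. Each of $d(z,z')$ and $\psi(y)-\psi(y')$ exceeds the sum of its two new values by at most $1$, so both claims follow by addition.

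If the top level contains no edge, remove it, and move each marked cell in it down one level. If $y$ is not bad, move it further to a neighbor given by (\ref{closed}), which increases $\psi(y)$ by $1$. Apply induction, and add the marked cells of the removed level and the cell below $y$. This adds at most five cells and increases the right side by at least five.
\end{proof}

A rectangle $R$ is {\dof filled at level $n$} if no connected set of vacant cells in $R\times[0,n]$ meets both levels $0$ and $n$. This event is increasing, and it passes to later levels and to subrectangles. By following discrepancy paths we see that
\begin{equation}\label{couple}
\text{if $R$ is filled at level $n$, the process contains $\zeta^R_t$ for all $t\ge nM$.}
\end{equation}
The next two lemmas allow any initial configuration, and any domain containing the rectangles involved. We may therefore also apply them with time measured from a later level.

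\begin{lemma}[persistence]\label{persist}
Let $R$ have shorter side $k\ge2$. Suppose that $R$ is filled at level $m$, or that $R$ is initially full and $m=0$. Let $z\in R\times[m,n]$ be vacant, and let $V$ be its component among the vacant cells of $R\times[0,n]$.
\begin{itemize}
\item[\rm(i)] If $R\times[0,n]$ contains no dense set with at least $k-1$ lethal cells, then $V$ does not touch two opposite sides of $R$, and any two cells of $V$ lie in a common dense set.
\item[\rm(ii)] If $R\times[0,n]$ is $\ell$-calm and $\ell<k$, then {\rm(i)} applies and $V$ has diameter less than $\ell$. Moreover, $V$ is closed for $\{u,v\}$ if $z$ is at distance at least $\ell$ from the sides with outward normals $u$ and $v$.
\end{itemize}
\end{lemma}

\begin{proof}
All cells of $V$ at level $0$, if there are any, are lethal. Add the cells of $V$ one at a time, in order of level. At any stage, a component that avoids the sides with outward normals $u,v$ is closed for $\{u,v\}$.

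Consider the first added cell that makes a component touch two opposite sides, say columns $1$ and $k'\ge k$, and let it be in column $j$. If $j>1$, it is adjacent to an earlier component touching column $1$. That component is closed, so Lemma \ref{toom} gives a connected subset, adjacent to the new cell, with at least $j-1$ lethal cells. If $j<k'$, a different component similarly supplies $k'-j$ lethal cells. Together with the new cell these subsets form a dense set with at least $k-1$ lethal cells, which is excluded. So $V$ is closed for some corner, and Lemma \ref{toom} gives (i). Part (ii) follows.
\end{proof}

We state growth lemmas for the upward direction, and use them in all four.

\begin{lemma}[merging]\label{merge}
Let $R=[1,w]\times[1,h]$ and $R'=[1,w]\times[1,h']$, where $h'>h$. Let $B=[x_1,x_2]\times[y_1,h']\subseteq R'$, with both sides of $B\cap R$ at least $4\ell$. Put $n=m+42|R'\setminus R|+2\ell$. If $R$ and $B$ are filled at level $m$ and $R'\times[0,n]$ is $\ell$-calm, then $R'$ is filled at level $n$.
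\end{lemma}

\begin{proof}
Use the corner $\{-e_1,-e_2\}$, and put
$$G=\{(x,y)\in R':x\ge x_1+\ell,\ y\ge h-2\ell\},\qquad N=[x_2+1,w]\times[h+1,h'].$$
By Lemma \ref{persist}(ii) for $R$ and $B$, the vacant cells of $(G\setminus N)\times[m,n]$ lie in a finite closed set. Add to it the vacant cells of $N\times[m,n]$. Since the left and lower neighbors of $N$ are in $G$, the result $V$ is closed once we declare the cells of $N\times\{m\}$ to be lethal and bad.

Suppose that a component of $V$ meets both $N\times\{m\}$ and $G\times[n-\ell,n]$. Lemma \ref{toom} then gives $W$ with $|W|>42|N|+\ell$, and with at least $|W|/6-|N|\ge|W|/7$ cells that are bad in the original sense. This contradicts calmness. So the vacant cells of $G\times[n-\ell,n]$ lie in a finite closed set. By Lemma \ref{toom}, they contain no connected set of diameter $\ell$. The same holds for the mirror image $G'$ of $G$, defined by $x\le x_2-\ell$, and for $R$.

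If $R'$ were not filled at level $n$, then $R'\times[n-\ell,n]$ would contain a connected vacant set of diameter $\ell$. The sites of such a set lie entirely within one of $R$, $G$, $G'$.
\end{proof}

For a $k$-square $S$, let $S^+$ be the concentric $3k$-square, and define
$$P(k):=\P\big(S\text{ is filled at level $k^5$ by }\xi^{S^+}\big),\qquad a_k:=-\tfrac1k\log P(k).$$

\begin{lemma}[diagonal]\label{diag}
If $k\ge k_0$ and $K\ge k^2$, then $a_K\le(1+k^{-1/3})(a_k+1/k)$.
\end{lemma}

\begin{proof}
First let $K\le k^4$, and put $\ell=\lfloor\sqrt k\rfloor$. Cover the diagonal of a $K$-square $S$ by at most $K/(k-4\ell)+1$ sub-squares of side $k$, consecutive ones overlapping in at least $4\ell$ rows and columns. Ask that each be filled at level $k^5$, and that $S\times[0,K^5]$ be $\ell$-calm. The last event has probability at least $1/2$.

Two uses of Lemma \ref{merge} attach each new square to the square already filled: first with the part of it in the old columns, then sideways with all of it. Hence $S$ is filled at level $K^5$, and FKG gives $a_K\le(1+6/\sqrt k)a_k+k^{-2}$. Any $K\ge k^2$ is reached from $k$ by steps of this kind, and the errors are summable.
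\end{proof}

We also need droplets to absorb configurations about which very little is known. A configuration {\dof crosses} a rectangle $B$ upward if, for each row $y$ of $B$, it has a site in row $y$ or $y+1$ and in a column of $B$.

Let $L\ge k_0$ and $\ell=\lceil\log L\rceil$. For a site $(x_0,y)$ and a level $n$, put $n_0=n+3\ell$ and
$$\Gamma=\big\{\big((x,y),\,n_0+|x-x_0|\big):|x-x_0|\le4\ell\big\}.$$
There is a {\dof spark} at this site and level if
\begin{itemize}
\item[(S1)] one of $(x_0,y)$, $(x_0,y+1)$ is occupied at time $nM$, and neither has a death mark in levels $n,\dots,n_0$; and
\item[(S2)] no dense set $W$ with $|W|<\ell$ comes within distance $|W|$ of $\Gamma$.
\end{itemize}
A rectangle {\dof sparks} during an interval $I$ of levels if each of its rows has a spark in every subinterval of $L^4$ levels. This is an increasing event.

\begin{lemma}[sparks]\label{spark}
Let $B$ have sides at most $L$, and let $I$ have at most $L^{10}$ levels. The probability that $B$ is crossed upward throughout $I$ but does not spark during $I$ is at most $e^{-L^2}$.
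\end{lemma}

\begin{proof}
Condition (S2) and the absence of deaths in (S1) depend only on marks in levels $[n,n+9\ell]$. For one cell of $\Gamma$, (S2) fails with probability at most $\sum_{j\ge1}(2j+1)^3e^{-20j}\le10^{-6}$. By FKG, the two conditions hold with probability at least $e^{-\ell/2}\ge1/L$.

Given a row and a subinterval, make $2L^3$ trials, $10\ell$ levels apart. At each, choose an occupied site supplied by the crossing. The probability that every trial finds such a site but gives no spark is at most $e^{-2L^2}$. Now sum over rows and subintervals.
\end{proof}

\begin{lemma}[absorption]\label{absorb}
Let $R$ have sides at least $4\ell$. Let $B$ lie directly above $R$, within its columns, and let the smallest rectangle $R'$ containing both have sides at most $L$. Suppose that $R$ is filled at level $m$, that $R'\times[0,m+L^6]$ is $\ell$-calm, and that $B$ sparks during $[m,m+L^6]$. Then $R'$ is filled at level $m+L^6$.
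\end{lemma}

\begin{proof}
It suffices to add one row $y$ to $R$ within $2L^4$ levels. Wait for a spark at some $(x_0,y)$ and level $n$. Choose a $4\ell$-square $B_0\subseteq R$ that has top row $y-1$ and meets column $x_0$. Let $B_1$ be $B_0$ extended by row $y$. We claim that $B_1$ is filled at level $n+9\ell$. Lemma \ref{merge} then adds the whole row.

By (S2), no cell within distance $1$ of $\Gamma$ is bad. By (S2) and Lemma \ref{persist}, none of these cells in $B_0$ is vacant. So $(x_0,y)$ is occupied by time $n_0M$, and occupation then spreads along row $y$ by one site per level. Thus no cell of $\Gamma$ in $B_1$ is vacant.

Suppose that a path of vacant cells in $B_1$ leads from level $0$ to level $n+9\ell$. Along it, the level minus $n_0+|x-x_0|$ changes sign in steps of at most $1$, so it vanishes at some cell $z$. This cell is not in $\Gamma$, so it is in $B_0$. Its vacant component in $B_0$ has diameter less than $\ell$, so the path later leaves $B_0$, through a cell $z'$ of that component in row $y-1$. A dense set $W$ contains $z$ and $z'$. Then $|W|<\ell$, and $z$ is within distance $|W|$ of $\Gamma$, contrary to (S2).
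\end{proof}

We turn to lifetimes. Once a boundary line of the domain is empty, it stays empty. Let $q_k$ be the probability that the top row of the half-strip $[1,k]\times(-\infty,0]$, started full, is empty at time $2Mk^9$. Put $b_k=-k^{-1}\log q_k$. In one unit of time, a line of $k$ sites has a death at every site and no birth mark with probability at least $(\mu/6)^k$. Together with Lemmas \ref{dense} and \ref{persist}(i), this gives
\begin{equation}\label{qk}
(\mu/6)^k\le q_k\le k^{12}(C_1\mu)^{k-1}\le e^{-2k}\qquad(k\ge k_0).
\end{equation}
Let $R$ have one side at most $k$ and the other equal to $m$. By removing its $m$ lines in turn, we get from any initial state
\begin{equation}\label{tail}
\P\big(R\text{ is nonempty after $n$ periods}\big)\le\P\big(\mathrm{Bin}(n,q)<m\big)\le2^me^{-qn/2}
\end{equation}
for the process confined to $R$. Here we may use periods of length $1$ and $q=(\mu/6)^k$, or periods of length $2Mk^9$ and $q=q_k$. The next lemma is a converse.

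\begin{lemma}[lifetime]\label{life}
Let $k\ge k_0$ be a multiple of $4$, and let $0\le\beta\le b_k-C_2(\log k)/k$. Then
\begin{equation}\label{lives}
\parbox{0.85\textwidth}{for every multiple $K\ge k^2$ of $4$ and every $K$-square $S$, with probability at least $1/2$, $\zeta^S$ has no empty line up to time $2Me^{\beta K}$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be a $k$-square. We first prove that for integers $n\ge1$,
\begin{equation}\label{renew}
\P\big(\zeta^S\text{ has an empty line by time }nM\big)\le3knq_k.
\end{equation}
Put $\Delta=k^9$. Call a $(k/4)$-square {\dof broken} if its cells of levels $[0,2\Delta]$ contain a dense set with at least $k/4-1$ lethal cells. By Lemma \ref{persist}(i), no connected vacant set joins opposite sides of an unbroken square that starts full. Let $F$ be the event that $S$ contains five disjoint broken squares. By independence,
$$\P(F)\le k^{70}(C_1\mu)^{5k/4-5}\le q_k/2.$$

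Suppose that $\zeta^S$ has an empty line by time $2\Delta M$, say a row in the upper half. Let $R$ be the part of $S$ at or below this row. Then the top row of $\zeta^R$ is empty. With probability at most $q_k$, the same is true for the half-strip below that row. Otherwise a discrepancy path, vacant for $\zeta^R$, joins the top of $R$ to its bottom. The four squares along the top of $R$ are then broken. The path also joins opposite sides of some $(k/4)$-square in the next $k/4$ rows, so $F$ occurs. Hence an empty line appears without $F$ with probability at most $2kq_k$.

Now assume that $F$ fails and that no line is empty by time $2\Delta M$. Take $L=k$ and $\ell=\lceil\log k\rceil$. Choose $k^2$ intervals $I$ of $10k^6$ levels in $[\Delta,2\Delta]$, separated by gaps of $k^6$ levels. The events that $S\times I$ meets a dense set of size between $\ell$ and $k^2$ are independent, and each has probability at most $1/2$. So, by Lemmas \ref{dense} and \ref{spark}, outside an event of probability at most $2^{2-k^2}\le q_k/2$ there is an $I$ with two properties. First, $S\times I$ is $\ell$-calm. Second, every subrectangle of $S$ that is crossed in some direction throughout $I$ sparks in that direction.

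Measure time from the start of $I$, and divide $S$ into 16 tiles of side $k/4$. An unbroken tile has no empty line, and it is filled at level $\ell$ by Lemma \ref{persist}(i) and calmness. At most four tiles are broken. If some row of tiles has no broken tile, then three absorptions fill that row. Otherwise each row has exactly one. In that case we fill two adjacent unbroken tiles of the bottom row, and absorb an unbroken tile above them in each further row. Either way we have filled a rectangle joining opposite sides of $S$. Since $S$ has no empty line, two more absorptions fill $S$.

By (\ref{couple}), $\zeta^S$ therefore agrees from time $2\Delta M$ onward with the process restarted full at time $\Delta M$. We have shown that, except with probability $3kq_k$, this agreement holds and no line is empty by time $2\Delta M$. Applying this to the processes restarted at times $j\Delta M$, for $0\le j<n$, gives (\ref{renew}).

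The top row of a half-strip of width $K$ contains the top rows of $\lfloor K/k\rfloor$ disjoint $k$-squares. So (\ref{renew}) gives $q_K\le(K^{11}q_k)^{\lfloor K/k\rfloor}$. For $k^2\le K\le k^5$ it follows that $b_K\ge b_k-C(\log k)/k$. Any multiple $K\ge k^2$ of $4$ is reached by such steps through multiples of $4$, so the same bound holds for it with a larger $C$. Finally apply (\ref{renew}) with $K$ in place of $k$.
\end{proof}

Write $\Lambda(t)$ for a square of side $\lceil(\log t)^2\rceil$ centered as nearly as possible at $0$.

\begin{lemma}[slow decay]\label{slow}
Let $x>1$ and $\eps>0$. If $\mu$ is small enough and $p\ge\mu^x$, then $\P\big(0\in\xi^{\Lambda(t)}_t\big)\ge t^{-(x-1/2)-\eps}$ for all large $t$.
\end{lemma}

\begin{proof}
We may take $p=\mu^x$. Put $N=\lceil\mu^{-1/2}\rceil$ and $\Theta=16N$. Divide $[0,2N]^2$ into the layers $Y_0=\{0\}$ and $Y_j=[0,2j]^2\setminus[0,2j-2]^2$ for $1\le j\le N$. Ask that $0$ be initially occupied, along with a site in each of the segments $[0,2j-2]\times\{2j\}$ and $\{2j\}\times[0,2j-2]$. This has probability at least $p\prod_j(jp/2)^2\ge p(pN/2e)^{2N}$.

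Choose one such site in each segment. Ask that the chosen sites have no deaths before time $N\Theta$, and that $Y_j$ have none during $[(j-1)\Theta,(j+2)\Theta]$. The total length of these intervals is $O(N^3)$, so this has probability at least $e^{-CN}$.

The other sites of $Y_j$ can be ordered so that each has two neighbors among $Y_{j-1}$, the chosen sites, and its predecessors. There are at most $8N$ of them. So with probability at least $1/2$, independently in $j$, they receive birth marks in that order during $[(j-1)\Theta,j\Theta]$.

On these events, $Y_j$ is full during $[j\Theta,(j+2)\Theta]$. Each site then has an interval of non-vacant cells, and the intervals of neighboring sites overlap. No vacant path can pass this barrier, so the square is filled. Thus $a_{2N+1}\le\log(\sqrt\mu/p)+C$. By Lemma \ref{diag}, $a_K\le(x-1/2+\eps/2)\log\mu^{-1}$ for all large $K$.

Take $K=\lceil\log t/\log(1/(2C_1\mu))\rceil$, and let $S$ be a $K$-square containing $0$. By Lemmas \ref{dense} and \ref{persist}(i),
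$$\P(0\notin\zeta^S_t)\le K^2t(C_1\mu)^{K-1}+e^{-20}\le1/2$$
for large $t$. Now (\ref{couple}) and FKG give $\P(0\in\xi_t^{\Lambda(t)})\ge P(K)/2$.
\end{proof}

The last display also shows that $\nu$ has density at least $1/2$.

\section{Upper Bound}\label{sec:ub}

Say that the process {\dof invades} if, almost surely, $\xi_t$ and $\xi^1_t$ eventually agree at each site. This implies convergence to $\nu$, and excludes dying out. Our first aim is a criterion for invasion.

A {\dof helper} of size $k$, duration $T$ and weight $\pi$ consists of a square $\Lambda$ of side at most $k^4$, a rectangle $B\subseteq\Lambda$ with sides at least $k$, and an interval $I\subseteq[0,T^2]$ of at least $T$ levels. We require that, with probability at least $\pi$, the process $\xi^\Lambda$ crosses $B$ in all four directions throughout $I$.

\begin{lemma}[amplification]\label{amplify}
Suppose that there is a helper with $k\ge k_0$ and $e^k\le T\le e^{k^2}$, and that $p,\pi\ge e^{-k^2}$. If $\sqrt T/20\le K\le\sqrt T/10$, then
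$$P(K)\ge\big(k^{-5}\min\{1,K\pi\}\big)^{2K/k}.$$
\end{lemma}

\begin{proof}
Put $D=k^4$, $L=2D$, $\ell=\lceil\log L\rceil$ and $\ell'=\lfloor D/4\rfloor$. Let $S$ be a $K$-square. Ask that its lower left $D$-square be initially full, and that $S\times[0,T^2]$ be $\ell'$-calm. This has probability at least $p^{D^2}/2$, and it makes the small square filled at level $\ell'$.

Starting at level $\ell'+\min I$, we enlarge the filled rectangle alternately upward and to the right, by $k$ lines at a time (fewer at the end). There are $J=\lceil(K-D)/k\rceil\le K/k$ steps in each direction. We allot $45kK$ levels to each, so all steps take place during $I$.

Consider an upward step, with $R$ filled at level $m$. Translate the helper so that $\Lambda$ lies within the columns of $R$ and $B$ lies directly above $R$. Let $R_1\subseteq R$ be a $D$-square along the top of $R$ that spans the columns of $\Lambda$. Let $R_1'$ be $R_1$ extended by the new rows. Let $H$ be the crossing event of the translated helper. Call this position {\dof successful} if $H$ occurs, the part of $B$ in the new rows sparks for $\xi^\Lambda$ during $[m,m+2L^6]$, and $R_1'\times[m,m+2L^6]$ is $\ell$-calm. Success is increasing, and its probability is at least $\frac34\P(H)$ by Lemmas \ref{dense} and \ref{spark} and FKG.

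One successful position completes the step. Indeed, by Lemma \ref{persist}(i) for $R$, no connected vacant set in $R_1\times[m,m+\ell]$ joins levels $m$ and $m+\ell$. So Lemma \ref{absorb}, with time measured from level $m$, fills $R_1'$ by level $m+2L^6$. Then Lemma \ref{merge}, with $\ell'$, extends the new rows across $R$ within a further $42kK+2\ell'$ levels.

At the $j$th step in either direction there are $n\ge jK/(4JD)$ positions with disjoint squares $\Lambda$. Their events $H$ are independent. Keep $\min\{n,\lfloor1/\P(H)\rfloor\}$ of them, and let $s\le1$ be the sum of their probabilities. By inclusion--exclusion, some position is successful with probability at least
$$\tfrac34s-\tfrac12s^2\ge\tfrac18\min\{1,n\pi\}.$$
Since $T^2\le K^5$ and $\prod_{j\le J}(j/J)\ge e^{-J}$, FKG gives
$$P(K)\ge\tfrac12p^{D^2}\Big(\frac{\min\{1,K\pi\}}{32eD}\Big)^{2J}.$$
Finally, $p^{D^2}/2\ge2^{-2K/k}$ and $64eD\le k^5$.
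\end{proof}

\begin{lemma}[invasion]\label{invade}
Let $k\ge k_0$, $1\le\beta\le\log(6/\mu)$ and $p\ge e^{-k^2}$. Suppose that $\zeta^S$ has the property in {\rm(\ref{lives})} for all multiples $K\ge e^{k/3}$ of $4$. If there is a helper of size $k$, duration $e^{\beta k}$ and weight $k^{24}e^{-\beta k}$, then the process invades.
\end{lemma}

\begin{proof}
Write the weight as $e^{-\alpha k}$, so that $\beta-\alpha\ge24(\log k)/k$. Let $K$ be a multiple of $4$ between $e^{\beta k/2}/20$ and $e^{\beta k/2}/10$. Lemma \ref{amplify} gives
$$a_K\le(2\alpha-\beta)_++11(\log k)/k.$$
By (\ref{couple}), (\ref{lives}) and FKG, a $K$-square $S$ with $\Lambda=S^+$ is a helper of size $K$, duration $e^{\beta K}$ and weight $P(K)/2$. So we may replace $(k,\alpha)$ by $(K,\alpha')$, where $\alpha'=(2\alpha-\beta)_++12(\log k)/k$. We have
$$\beta-\alpha'\ge\min\big\{\tfrac32(\beta-\alpha),\ \beta-12(\log k)/k\big\},$$
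so the step can be repeated indefinitely, and $\alpha$ tends to $0$. Hence $\liminf a_K=0$, and Lemma \ref{diag} shows that $a_K\to0$.

Let $Q_m=[-m,m]^2$ and $n_m=(2m+1)^5$. For large $m$ put $k=\lceil100\log m\rceil$ and $\ell=\lfloor k/5\rfloor$, so that $P(k)\ge m^{-1/2}$. We pass from $Q_m$ to $Q_{m+1}$ by adding four lines in turn. For each, consider $k$-squares that have one boundary line in the new line and otherwise lie in the current rectangle. At least $m/(3k)$ of them have disjoint enlargements. Except with probability $O(m^{-2})$, one of these squares is filled at level $k^5$ for each of the four lines, and $Q_{m+1}\times[0,n_{m+1}]$ is $\ell$-calm. In that case, by Lemma \ref{merge}, if $Q_m$ is filled at level $n_m$ then $Q_{m+1}$ is filled at level $n_{m+1}$.

By FKG, with positive probability $Q_m$ is filled at level $n_m$ for all large $m$. By ergodicity, this holds almost surely for $x_0+Q_m$ with some random $x_0$. Almost surely, $Q_{2m}\times[0,n_{m+1}]$ is also $\lfloor m/2\rfloor$-calm for all large $m$. Fix a site $x$, and let $n\in[n_m,n_{m+1}]$ with $m$ large. By Lemma \ref{persist}(ii), the vacant component of $(x,n)$ reaches neither level $0$ nor the boundary of $x_0+Q_m$. So no discrepancy path between $\xi^1$ and $\xi$ starts in that cell.
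\end{proof}

\begin{lemma}[finite-size criterion]\label{crit}
If $\P\big(\xi^{\Lambda(t)}_t\ne\emptyset\big)\ge(\log t)^{C_3}/t$ for some $t\ge t_0$, then the process invades.
\end{lemma}

\begin{proof}
Let $L=\lceil(\log t)^2\rceil$ and $\Lambda=\Lambda(t)$. Let $k$ be the least multiple of $4$ with $q_k\le L^7/t$. By (\ref{qk}),
$$2k_0\le\frac{\log t}{2\log(6/\mu)}\le k\le\tfrac12\log t+4.$$
In particular, $\log t\le k^{3/2}$ and $L\le(k-3)^4$.

The {\dof closure} of a finite set is obtained by repeatedly adding sites that have two neighbors in it. It is a union of rectangles at mutual $\ell^1$-distance at least $3$. In each of them the original set meets every boundary line and one of any two consecutive lines \cite{AL,H}. So it crosses each rectangle in all four directions. The closure of $\xi^\Lambda_s$ is nonincreasing in $s$.

Call a rectangle {\dof thick} if both sides are at least $k-3$. Suppose that the closure has no thick rectangle at time $t/2$. Its rectangles evolve separately from then on. Since $q_{k-4}>L^7/t$ and $2Mk^9\le L^5$, the bound (\ref{tail}) shows that they are all empty at time $t$, except with probability $L^2e^{-L}\le t^{-2}$.

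Hence, with probability at least $(\log t)^{C_3}/(2t)$, the closure has a thick rectangle at all times up to $t/2$. Choose $L^2+1$ disjoint intervals of at least $t/L^3$ levels before time $t/2$. The closure changes at most $L^2$ times, so it is constant on one of them. There are at most $L^4$ rectangles in $\Lambda$. By the pigeonhole principle, some fixed thick rectangle is crossed in all four directions throughout some fixed interval with probability at least $(\log t)^{C_3}/(tL^7)$.

Put $\beta=(\log t-C_4\log k)/k$. As $b_k\ge(\log t-7\log L)/k$, Lemma \ref{life} gives (\ref{lives}) if $C_4$ is large. Also $1\le\beta\le\log(6/\mu)$ and
$$tk^{-C}\le e^{\beta(k-3)}\le t/L^3.$$
So, if $C_3$ is large, we have a helper as required by Lemma \ref{invade}, with size $k-3$. Finally, the hypothesis implies $p\ge1/(tL^2)\ge e^{-(k-3)^2}$.
\end{proof}

To deduce Theorem \ref{main}, we must show that occupation is rarely caused by a cluster larger than $\Lambda(t)$. For a rectangle $R$, let $\phi(R)$ be the sum of its two side lengths.

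A {\dof particle} is a segment $\{x\}\times[s,s']$ without death marks, of one of two kinds. Either $s=0$ and $x$ is initially occupied; or $(x,s)$ is a birth mark, and two {\dof parents} are specified. The parents are older particles, present at time $s$, at distinct neighbors of $x$. A {\dof diagram} is a finite set of disjoint particles that contains the parents of its members and is connected under the parent relation. Its {\dof box} is the smallest rectangle containing its sites, or equivalently those of its initial particles. Put
$$f(B,t):=\P\big(\text{some diagram with box $B$ has a particle present at time $t$}\big).$$
The ancestors of an occupied site form a diagram, and the particles of a diagram are occupied in the process confined to its box. Hence, if $B$ has shorter side $k$,
\begin{gather}
\rho_t\le\sum_{Q\ni0}f(Q,t),\label{sumQ}\\
f(B,t)\le\P(\xi^B_t\neq\emptyset)\le2^{\phi(B)}\exp\big[-(\mu/6)^kt/2\big].\label{ftail}
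\end{gather}

At any time, the particles of a diagram that have been born so far form components, which we call {\dof clusters}. A birth either leaves all their boxes unchanged, or merges two clusters whose boxes are within $\ell^1$-distance $2$. Since $\phi$ is subadditive under such mergers, a diagram with box $B$ has at least $n=\lceil\phi(B)/2\rceil$ initial particles. Thus, when $2ekp\le1$,
\begin{equation}\label{static}
f(B,0)\le\binom{|B|}{n}p^n\le(2ekp)^k.
\end{equation}

Case (a) of the next lemma is used in this section, and case (b) in the next.

\begin{lemma}[diagram bound]\label{diagram}
Suppose that either
\begin{itemize}
\item[\rm(a)] $\theta=1$, $\gamma=2/5$, $\chi=9/10$ and $\omega=4/5$; or
\item[\rm(b)] $0<\theta\le1/2$, $1/2<\gamma<1$, $\chi=(1-\gamma)/\gamma$ and $\omega=\gamma$.
\end{itemize}
Let $A$ be sufficiently large in terms of $\gamma$, and put $F(B)=\theta^{\phi(B)+1}e^{-A\phi(B)^\chi}$. Assume that $p\le\theta^3e^{-3A}$, and that every rectangle $B$, with shorter side $k$, satisfies
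\begin{equation}\label{hyp}
\sum_{\kappa\ge0}2^{\omega\kappa}\min\big\{F(B),f(B,\lfloor2^{\kappa-1}\rfloor)\big\}\le\theta^{\phi(B)+1-k}e^{-A\phi(B)^\chi/20}.
\end{equation}
Then $f(Q,0)\le F(Q)$ for every rectangle $Q$.
\end{lemma}

\begin{proof}
In this proof $C$ may depend on $\gamma$, but not on $A$ or $\theta$. We use induction on $\phi=\phi(Q)$; the case $\phi=2$ is immediate. We need the BK inequality \cite{BK}: the probability that finitely many increasing events have disjoint space-time witnesses is at most the product of their probabilities. (For the marks it follows by cutting time into short intervals and applying the version for general product spaces \cite{AGH}.)

\medskip\noindent{\em Pieces.}
Take a diagram with box $Q$ that has as few particles as possible. Follow it backward in time. At each merger, continue with a cluster whose box has the larger $\phi$, and call the other cluster a {\dof piece}. We end at one initial particle, which we also call a piece. Particles in no piece form the {\dof spine}.

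If a piece has a box with $\phi$-value above $2\phi/3$, then there are two disjoint diagrams with such boxes, both strictly inside $Q$. By BK and induction, this has probability at most
$$\phi^8\theta^{4\phi/3+2}e^{-(4/3)A\phi^\chi}\le F(Q)/2.$$
Assume from now on that there is no such piece.

Number the pieces $0,1,\dots$ in order of the times $0=\tau_0<\tau_1<\cdots$ at which they join. Let piece $j$ have box $B_j$, and put $\phi_j=\phi(B_j)$. For $j\ge1$, the birth at time $\tau_j$ has one parent in piece $j$. Let $z_j$ be the site of the other parent. It is within $\ell^1$-distance $2$ of $B_j$.

\medskip\noindent{\em Chains.}
For $u\in\{\pm e_1,\pm e_2\}$, write $h_u(R)=\max_{x\in R}\langle x,u\rangle$. From the parent at $z_j$, move repeatedly to a parent at which $\langle\cdot,u\rangle$ is no smaller, until reaching a piece $i=i(j,u)<j$. Such a move is always possible in the spine. Therefore
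$$s_{j,u}:=h_u(B_i)-\langle z_j,u\rangle\ge0.$$
Moreover, a lattice path from $B_i$ to $z_j$ carries birth marks of the spine at increasing times in $[\tau_i,\tau_j)$. Its length is at least the $\ell^1$-distance $d_{j,u}$ from $z_j$ to $B_i$.

The {\dof $u$-chain} starts at a piece attaining $h_u(Q)$ and follows $j\mapsto i(j,u)$ down to $0$. Discard the pieces that are on no chain, and renumber the others $0,\dots,m$. Let $U_j$ be the set of directions whose chain contains $j$. These sets determine the four chains. Put $g_j=\sum_{u\in U_j}\big(h_u(B_j)-\langle z_j,u\rangle\big)$. Summing along the chains gives
\begin{equation}\label{span}
\sum_{j=1}^mg_j=\phi-2+\sum_{j=1}^m\sum_{u\in U_j}s_{j,u}.
\end{equation}
Since $z_j$ is within $\ell^1$-distance $2$ of $B_j$, we have $g_j\le\phi_j$. If the directions in $U_j$ are parallel, then $g_j\le\phi_j+1-k_j$, where $k_j$ is the shorter side of $B_j$.

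Call $j\ge1$ {\dof small} if $\phi_j^{1-\chi}\le\phi^{1-\chi}/100$. In case (a), call $j$ {\dof timed} if it is small. In case (b), call it timed if it is small and the directions in $U_j$ are parallel. For timed $j$, let $\kappa_j$ be the least $\kappa\ge0$ with $\tau_j\le2^\kappa$. For other $j$, put $\kappa_j=0$. The {\dof record} of the diagram consists of $m$, $B_0$, and $(B_j,U_j,z_j,\kappa_j)_{1\le j\le m}$.

\medskip\noindent{\em Probability of a record.}
Given $u$ and $\kappa$, let $d$ be the sum of $d_{j,u}$ over timed $j$ in the $u$-chain with $\kappa_j=\kappa$. The first $d_{j,u}$ steps of the corresponding paths carry, in all, $d$ birth marks at increasing times before $2^\kappa$. The probability that such paths exist, starting in the prescribed boxes, is at most
$$\frac{(4\cdot2^\kappa)^d}{d!}\prod_j|B_j|\le e^{11\cdot2^\kappa-d}\prod_j|B_j|.$$
Let $\lambda_\kappa=2^{-\gamma\kappa}/20$ if $2^{(1-\gamma)\kappa}\le\phi^\chi$, and $\lambda_\kappa=0$ otherwise. Then $4\sum\lambda_\kappa\le1$ and $\sum\lambda_\kappa2^\kappa\le C\phi^\chi$. Take the geometric mean of the above bounds with weights $\lambda_\kappa$, giving the remaining weight to the trivial bound. The event $E$ that the paths exist for all $u$ and $\kappa$ thus satisfies
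$$\P(E)\le e^{C\phi^\chi}\prod_{j=1}^m|B_j|\prod_{u\in U_j}e^{-\lambda(j)d_{j,u}},$$
where $\lambda(j)=\lambda_{\kappa_j}$ for timed $j$, and $\lambda(j)=0$ otherwise.

Piece $j$ occurs with probability at most $f_j:=\min\{F(B_j),f(B_j,\lfloor2^{\kappa_j-1}\rfloor)\}$, by induction. Put $r=A\phi^{\chi-1}$, and choose $\eta\in(0,1/100]$ with $(1+\eta)(2/3)^{1-\chi}\le1-\eta$. Then $(1+\eta)r\phi_j\le(1-\eta)A\phi_j^\chi$ for every $j$, and $(1+\eta)r\phi_j\le(1/20-\eta)A\phi_j^\chi$ for small $j$. Define $w_j$ by
$$f_j=w_j\,e^{-(1+\eta)r\phi_j}\times\begin{cases}\theta^{\phi_j+1-k_j}&\text{if $j$ is timed,}\\ \theta^{\phi_j}&\text{otherwise.}\end{cases}$$
Using (\ref{hyp}) for timed $j$, and the definition of $F$ for the others, we get
\begin{equation}\label{wsum}
\sum_{\kappa_j}2^{\omega\kappa_j}w_j\le e^{-\eta A\phi_j^\chi}.
\end{equation}
The pieces and the spine are disjoint. By BK and (\ref{span}), a given record therefore occurs with probability at most
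\begin{equation}\label{record}
p\,\theta^{\phi-2}e^{C\phi^\chi-(1+\eta)r(\phi-2)}\prod_{j=1}^m\phi_j^2\,w_j\prod_{u\in U_j}(\theta e^{-r})^{s_{j,u}}e^{-\lambda(j)d_{j,u}}.
\end{equation}

\medskip\noindent{\em Sum over records.}
Fix the earlier boxes, and let $i=i(j,u)$ for some $u\in U_j$. We claim that the last product in (\ref{record}), summed over $z_j\in Q$ with all $s_{j,u}\ge0$, is at most $C\phi_i^2\phi_j^2\,2^{\omega\kappa_j}$. There are four possibilities.
\begin{itemize}
\item If $j$ is not small, there are at most $\phi^2\le C\phi_j^2$ terms.
\item If $j$ is small but not timed, we are in case (b), and two of the numbers $s_{j,u}$ determine $z_j$. The sum is at most $4$.
\item If $j$ is timed and $\lambda(j)>0$, the sum is at most $C\phi_i^2/\lambda(j)^2$ in case (a). In case (b) it is at most $C\phi_i/\lambda(j)$, since the factor $\theta^{s_{j,u}}$ controls one coordinate.
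\item If $j$ is timed and $\lambda(j)=0$, then $\phi^\chi<2^{(1-\gamma)\kappa_j}$. In case (a) the sum is at most $\phi(1+1/r)\le2\phi^{11/10}\le2\cdot2^{4\kappa_j/5}$. In case (b) it is at most $2\phi\le2\cdot2^{\gamma\kappa_j}$.
\end{itemize}
Each $i$ is used in this way for at most four values of $j$. Given $\phi_j$, there are at most $C\phi_j^3$ choices for $U_j$ and for $B_j$ relative to $z_j$. There are at most $\phi^2$ choices for $B_0$. Sum (\ref{record}) over $j=m,\dots,1$ in turn, using (\ref{wsum}) and $p\le\theta^3e^{-3A}$. The result is at most
$$F(Q)\cdot C\phi^2e^{(C-\eta A)\phi^\chi}\sum_{m\ge0}\Big(\sum_{x\ge2}Cx^{15}e^{-\eta Ax^\chi}\Big)^m,$$
which is at most $F(Q)/2$ when $A$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the process does not invade. Lemmas \ref{slow} and \ref{crit} imply that $p\le\mu^{5/4}$. Lemma \ref{crit} also gives
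\begin{equation}\label{local}
f(B,t)\le(\log t)^{C_3}/t\qquad\text{if $t\ge t_0$ and $\phi(B)\le(\log t)^2$.}
\end{equation}
Take $F$ as in case (a) of Lemma \ref{diagram}, with $A$ a large absolute constant. We claim that
\begin{equation}\label{nine}
\min\{F(B),f(B,t)\}\le t^{-9/10}\qquad\text{for all $B$ and all $t\ge1$.}
\end{equation}
If $t$ is below a large absolute constant, or if $\phi(B)>(\log t)^2$, then $F(B)\le1/t$. Otherwise, for $t\ge t_0$ we use (\ref{local}). In the remaining case, the shorter side $k$ of $B$ is at most $\mu^{-1/50}$, so (\ref{static}) gives $f(B,t)\le(\mu/6)^k$. Either this is at most $t^{-9/10}$, or (\ref{ftail}) gives $f(B,t)\le2^{(\log t)^2}\exp(-t^{1/10}/2)\le1/t$. This proves (\ref{nine}).

The minimum in (\ref{nine}) is thus at most $F(B)^{1/10}t^{-81/100}$. So the left side of (\ref{hyp}) is at most $CF(B)^{1/10}\le F(B)^{1/20}$, and Lemma \ref{diagram} applies. At most $x^3$ rectangles with $\phi$-value $x$ contain $0$. By (\ref{sumQ}) and (\ref{local}), for $t\ge t_0$,
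$$\rho_t\le\frac{(\log t)^{C_3+8}}t+\sum_{x>(\log t)^2}x^3e^{-Ax^{9/10}}\le\frac{(\log t)^C}t.$$

If $p>p_c$, this conclusion is false, so the process invades, which proves (ii). If $p<p_c$, the process dies out and so does not invade, and the bound holds. For fixed $t$, the density $\rho_t$ is continuous in $p$, since the state of $0$ depends on an almost surely finite set of initial sites. So the bound also holds at $p=p_c$.
\end{proof}

\section{Lower Bound}\label{sec:lb}

\begin{proof}[Proof of Theorem \ref{lower}]
Fix a small $\eps>0$, and let $p=\mu^{3/2+7\eps}$. We show that the process dies out when $\mu$ is small. Use case (b) of Lemma \ref{diagram}, with $\gamma=1/2+\eps$ and $\theta=\mu^{\gamma+\eps}$. Then $p\le\theta^3e^{-3A}$ for small $\mu$.

To check (\ref{hyp}), let $B$ have shorter side $k$, and put
$$q=(\mu/6)^k,\qquad T=8q^{-1}\log\big(2^{\phi(B)}/F(B)\big).$$
For $2^\kappa>T$, the bound (\ref{ftail}) gives $f(B,2^{\kappa-1})\le F(B)\exp(-q2^\kappa/8)$. So the left side of (\ref{hyp}) is at most
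$$CF(B)T^\gamma\le F(B)\theta^{-k}\cdot C(6\mu^\eps)^kA\phi(B)\log\mu^{-1},$$
where $C$ depends only on $\eps$. For small $\mu$, uniformly in $B$, the factor after the dot is at most $\exp\big(\frac{19}{20}A\phi(B)^\chi\big)$. This is (\ref{hyp}).

Hence $f(Q,t)\le F(Q)$, which is summable over $Q\ni0$. By (\ref{sumQ}), (\ref{ftail}) and dominated convergence, $\rho_t\to0$. Thus $p_c\ge\mu^{3/2+7\eps}$. Lemma \ref{slow} now shows that at $p=p_c$ we have $\rho_t\ge t^{-1-8\eps}$ for all large $t$.
\end{proof}

\section{Variant Models}

\begin{proof}[Proof of Theorem \ref{variant}]
Add birth marks of rates $r_3-r_2$ and $r_4-r_3$, which act only when there are at least three and four occupied neighbors respectively. The process remains monotone, and discrepancy paths exist as before. Define faulty cells, and choose the marks in Lemma \ref{slow}, using the original birth marks only. Then (\ref{closed}) and all the growth lemmas are unchanged.

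In diagrams, allow birth marks of every kind. Every birth still has two parents, so closures and boxes behave as before. The total birth rate enters in two places. The probability $(\mu/6)^k$ of emptying a line becomes $(\mu e^{-r_4}/2)^k$, and the constant $11$ in the bound on paths becomes $11r_4$. Only constants are affected.
\end{proof}

\section*{Open Problems}

\begin{itemize}
\item[(i)] Does $\log\rho_t/\log t$ converge for each $p\le p_c$? Is the limit at $p_c$ equal to $-1$, as in Conjecture \ref{conj}?
\item[(ii)] Can the logarithmic factor in Theorem \ref{main} be removed?
\item[(iii)] Does Theorem \ref{main} hold, with some $t_0$, for every $\mu$ at which $\nu$ is nontrivial? This would cover the simulations in \cite{LOFJ}.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AL} M. Aizenman and J. L. Lebowitz. Metastability effects in bootstrap percolation. {\em J. Phys. A} 21 (1988), 3801--3813.
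\bibitem{AGH} R. Arratia, S. Garibaldi and A. W. Hales. The van den Berg--Kesten--Reimer operator and inequality for infinite spaces. {\em Bernoulli} 24 (2018), 433--448.
\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. {\em J. Appl. Probab.} 22 (1985), 556--569.
\bibitem{C1} H.-N. Chen. On the stability of a population growth model with sexual reproduction on $\mathbb Z^2$. {\em Ann. Probab.} 20 (1992), 232--285.
\bibitem{C2} H.-N. Chen. On the stability of a population growth model with sexual reproduction on $\mathbb Z^d$, $d\ge2$. {\em Ann. Probab.} 22 (1994), 1195--1226.
\bibitem{D} R. Durrett. Some peculiar properties of a particle system with sexual reproduction. In {\em Stochastic Spatial Processes}, Springer, 1986.
\bibitem{FS} L. R. Fontes and R. H. Schonmann. Threshold $\theta\ge2$ contact processes on homogeneous trees. {\em Probab. Theory Related Fields} 141 (2008), 513--541.
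\bibitem{G} P. G\'acs. A new version of Toom's proof. Technical report, Boston University, 1995.
\bibitem{GH} J. Gravner and A. E. Holroyd. Local bootstrap percolation. {\em Electron. J. Probab.} 14 (2009), 385--399.
\bibitem{HT} I. Hartarsky and F. Toninelli. Kinetically constrained models out of equilibrium. arXiv:2212.08437.
\bibitem{H} A. E. Holroyd. Sharp metastability threshold for two-dimensional bootstrap percolation. {\em Probab. Theory Related Fields} 125 (2003), 195--224.
\bibitem{LOFJ} P. H. Lorenzoni, G. \'Odor, S. C. Ferreira and R. Juh\'asz. Slow activity decay in excitable models with discontinuous phase transitions by state-space reducibility. arXiv:2609.12862.
\bibitem{OS} S. Olesker-Taylor and A. Stauffer. Bootstrap percolation with recovery. arXiv:2612.31668.
\bibitem{SST} J. M. Swart, R. Szab\'o and C. Toninelli. Peierls bounds from Toom contours. arXiv:2202.10999.
\bibitem{T} A. L. Toom. Stable and attractive trajectories in multicomponent systems. In {\em Multicomponent Random Systems}, Dekker, 1980, 549--575.
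\end{thebibliography}

\end{document}
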